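\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[text={6.5in,9in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\CPb{\overline{\mathbb{CP}}{}^2}
\newcommand\RP{\mathbb{RP}^2_+}
\newcommand\ex{\operatorname{ex}}
\newcommand\tb{\overline{tb}}
\newcommand\Xo{X^\circ}
\newcommand{\inv}[1]{\langle #1\rangle}

\begin{document}

\title[An adjunction inequality for non-orientable surfaces]{An adjunction inequality for non-orientable surfaces and the unoriented four-ball genus of cables}
\author{Claude}
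\date{Autonomous unpublished manuscript}

\begin{abstract}
Ozsv\'ath, Stipsicz and Szab\'o bounded the normal Euler number of a non-orientable surface in the four-ball, and compared their bound with the adjunction inequalities of gauge theory, which require orientable surfaces. We prove an adjunction inequality that does not require orientability. It holds in indefinite four-manifolds and in every mod $2$ homology class. In particular, each Stein domain has a constant $C$ such that $e(F)\le 2b_1(F)+C$ for every closed surface $F$ in it. In the complement of a fiber of the elliptic surface $E(n)$ one can take $C=0$, which is sharp. The proof uses the $2$-adic valuations of singular Donaldson invariants. Combining the inequality with the invariant $\upsilon$, we determine the smooth $4$-dimensional crosscap number of the cables $K_{p,q}$ up to an additive constant, for a whole interval of slopes $q/p$, whenever $K$ has positive maximal Thurston--Bennequin number. The answer is the one predicted by Batson's non-orientable analogue of the Milnor conjecture.
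\end{abstract}

\maketitle

\section{Introduction}

In \cite{OSS}, Ozsv\'ath, Stipsicz and Szab\'o extract an integer $\upsilon(K)$ from the unoriented knot Floer homology of a knot $K\subset S^3$. They show that any surface $F\subset D^4$ bounded by $K$, orientable or not, satisfies
\begin{equation}\label{eq:OSS}
|e(F)-4\upsilon(K)|\le 2b_1(F).
\end{equation}
Here $e(F)$ is the normal Euler number and $b_1(F)=\dim H_1(F;\Z/2)$. They point out that \eqref{eq:OSS} resembles the adjunction inequalities of Kronheimer and Mrowka \cite{KM93,KM95}, except that the latter concern only orientable surfaces. The aim of this paper is to prove a non-orientable adjunction inequality, and to apply it to the four-ball.

Throughout, four-manifolds are smooth and oriented. Surfaces are smoothly embedded, and are connected unless we say otherwise. The \emph{excess} of a closed surface is
\[
\ex(F)=e(F)-2b_1(F).
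\]
It is additive under connected sum, and it vanishes for the standard projective plane $\RP\subset S^4$ with Euler number $+2$. If $F$ lies in a blow-up $W\#k\CPb$, let $\ell(F)$ be the number of exceptional spheres that meet $F$ an odd number of times. The following bounds are known.
\begin{enumerate}[label=(E-\arabic*)]
\item In $S^4$ we have $\ex(F)\le 0$, by Massey \cite{Mas}. His branched covering argument bounds the excess in any closed four-manifold, provided $[F]=0$ mod $2$; see also \cite{CF}.
\item In $\#k\CPb$ we have $\ex(F)+\ell(F)\le 0$, by Levine, Ruberman and Strle \cite[Theorem 10.1]{LRS}.
\item If $F$ is characteristic, the $10/8$ theorem bounds $e(F)$ linearly in $b_1(F)$; see \cite{Yas} and \cite[Section 10]{LRS}.
\end{enumerate}
None of these applies to a general class in an indefinite four-manifold. Some hypothesis is needed there, since $S^2\times S^2$ contains spheres of arbitrarily large square. As in the orientable case, our hypothesis is the non-vanishing of the Donaldson series $\DD^w_X$.

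\begin{theorem}\label{thm:main}
Let $X$ be a closed four-manifold with $b^+>1$, and let $T\subset X$ be a torus of square zero whose exterior $\Xo$ is simply connected. Suppose that, for some $w$ with $w\cdot T$ odd, $\DD^w_X$ does not vanish identically on the orthogonal complement of $[T]$. Then there is a constant $C$ such that, for every $k\geq 0$, every closed surface $F\subset \Xo\#k\CPb$ satisfies
\begin{equation}\label{eq:adj}
e(F)+\ell(F)\le 2b_1(F)+C.
\end{equation}
\end{theorem}

Connected sums with $\RP$ show that the coefficient $2$ cannot be lowered. We will deduce the following statement, in which no gauge theory appears.

\begin{theorem}\label{thm:stein}
For every compact Stein domain $W$ of real dimension four there is a constant $C$ such that \eqref{eq:adj} holds for all $k$ and all closed surfaces $F\subset W\#k\CPb$.
\end{theorem}

For the simply connected elliptic surfaces $E(n)$ without multiple fibers we find the best constant.

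\begin{theorem}\label{thm:elliptic}
If a closed surface $F\subset E(n)\#k\CPb$ is disjoint from a regular fiber, then
\[
e(F)+\ell(F)\le 2b_1(F).
\]
\end{theorem}

Thus Massey's upper bound for $S^4$ holds unchanged in the complement of a fiber of a $K3$ surface. This is a smooth phenomenon: by Freedman's work \cite{FQ}, that manifold contains locally flat spheres of arbitrarily large square. Over a base of genus one, disjointness can be replaced by a homological condition.

\begin{corollary}\label{cor:closed}
Let $F$ be a closed surface in the fiber sum of $E(n)$ and $T^2\times T^2$. If $F$ has even intersection number with the fiber, then $e(F)\le 2b_1(F)$.
\end{corollary}

Now recall that the \emph{smooth $4$-dimensional crosscap number} $\gamma_4(K)$ is the least $b_1(F)$ among surfaces $F\subset D^4$ bounded by $K$. Batson \cite{Bat} simplified the $(p,q)$ curve on a torus by \emph{pinch moves}, which attach a band in the torus between two adjacent strands. He conjectured that the resulting surfaces realize $\gamma_4$ for torus knots. The conjecture holds, exactly or within one, for various special families \cite{Bat,JVC,BKST}, and it fails for others \cite{Lobb,Longo}. To our knowledge it is open whether the error is bounded.

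Pinch moves apply equally well to the cable $K_{p,q}$ of any knot $K$, where $p$ is the longitudinal winding. Let $\vartheta(p,q)$ be the number of pinch moves needed to reach a curve with $p\le 1$. This number is read off from the Euclidean algorithm; see Lemma~\ref{lem:pinch}. The final curve is an unknot if $p$ is even and a copy of $K$ if $p$ is odd. Write $\tb(K)$ for the maximal Thurston--Bennequin number.

\begin{theorem}\label{thm:cables}
Suppose that $0<\rho<\tb(K)$. There is a constant $C=C(K,\rho)$ such that
\[
\vartheta(p,q)-C\le \gamma_4(K_{p,q})\le \vartheta(p,q)+\gamma_4(K)
\]
for all coprime positive integers $p,q$ with $q/p\le \rho$. If $K$ is the right-handed trefoil and $0<q/p<1/2$, then
\[
\vartheta(p,q)-2\le\gamma_4(K_{p,q})\le\vartheta(p,q)+1 .
\]
\end{theorem}

So for these companions Batson's formula is correct up to bounded error, with no condition on the continued fraction of the slope. The reason is that \eqref{eq:OSS} bounds the Euler number of a surface for $K_{p,q}$ from below, while \eqref{eq:adj} bounds it from above. The signature, which plays the second role in \cite{OSS}, is too weak for this purpose; see Example~\ref{ex:double}.

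The proof of Theorem~\ref{thm:main} uses instantons singular along $F$, as developed by Kronheimer and Mrowka \cite{KM93,KM11}. Their count is an integer. We show that adding two tubes to $F$ raises its $2$-adic valuation by four, while adding $\RP$ does not raise it. Any two surfaces in the same mod $2$ class become isotopic after such moves, by a theorem of Baykur and Sunukjian \cite{BS}. A surface of very large excess would therefore have an invariant of negative valuation, which is impossible.

The idea of deriving genus bounds from divisibility under stabilization goes back to Kronheimer \cite{Kro}, who used a local coefficient variable in place of the prime $2$. Singular instantons have been applied to non-orientable surfaces in the four-ball in \cite{KM21,DS}. Our local relations are versions of Bar-Natan's neck-cutting relation \cite{BN}.

Two limitations should be noted. We do not know whether \eqref{eq:adj} holds for surfaces in $X$ that meet $T$. Also, Theorem~\ref{thm:cables} says nothing about torus knots, since the unknot has $\tb=-1$.

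The paper is organized as follows. Section~\ref{sec:def} recalls what we need about singular instantons and defines an invariant $m$ of closed surfaces. In Section~\ref{sec:bound} we study $m$ under local moves, and bound the excess of a surface in terms of any homologous surface for which $m$ is finite. In Section~\ref{sec:adj} we construct such surfaces and prove the adjunction inequalities. Section~\ref{sec:comp} contains the computations for cables.

\section{Definition of $m$}\label{sec:def}

\subsection{Singular instanton homology}
We use the functor of \cite[Sections 2--5]{KM11}. Let $Y$ be a closed oriented three-manifold, $L\subset Y$ a link, and $\omega$ a one-manifold with boundary on $L$. Assume that each component of $Y$ contains a closed oriented surface that misses $L$ and meets $\omega$ an odd number of times. Then there is a finitely generated abelian group $I(Y,L,\omega)$.

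A cobordism is a triple $(W,F,\omega)$. The surface $F$ may be disconnected or non-orientable, and $\omega$ is a surface with boundary on $F$ and on the ends. The induced map counts anti-self-dual orbifold $SO(3)$ connections with holonomy of order two around $F$, whose class $w_2$ on $W\setminus F$ is dual to $\omega$. This map is defined over $\Z$, up to an overall sign, and it is compatible with gluing. When $F$ is closed, the map depends on $\omega$ only modulo boundaries and chains in $F$, with $\Z/2$ coefficients. We call such a class a \emph{bundle} for $F$.

From now on we take rational coefficients unless we say otherwise. We need four further facts.

\begin{enumerate}[label=(I-\arabic*),ref=(I-\arabic*)]
\item\label{I:mu} A cobordism map can be cut down by the classes $\mu(\Sigma)=-\frac14p_1^{\rm orb}/[\Sigma]$ for $[\Sigma]\in H_2(W;\Q)$, and by the analogous classes of loops and points in $W\setminus F$; see \cite[Section 2]{KM95} and \cite[Section 2]{KM22}. The operator $x=\mu(\mathrm{pt})$ commutes with the maps of connected cobordisms. If $\Sigma$ is an oriented surface disjoint from $F$, then $4\mu(\Sigma)$ is an integral class, and cutting down by such classes gives maps defined over $\Z$.

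\item\label{I:sigma} A point on an oriented link disjoint from $\omega$ defines an operator $\sigma$. It is obtained by evaluating $-\frac12$ times the Euler class of the plane on which the meridional holonomy acts by $-1$. These operators commute with each other and with $x$. Their base points can be moved freely along an oriented cobordism disjoint from $\omega$. They satisfy
\begin{equation}\label{eq:sigma}
\sigma^2=2-x.
\end{equation}
This is \cite[Proposition 4.1]{Kro}, in the form stated in \cite[Section 2.1]{XZ}; see also \cite[Proposition 2.4]{KM22}.

\item\label{I:munoz} Let $S$ be a closed oriented surface of positive genus. The group $I(S^1\times S,\emptyset,S^1\times\mathrm{pt})$ is spanned by the relative invariants $\xi_l(y)$ of $D^2\times S$ with the bundles $D^2\times\mathrm{pt}+l[S]$. Here $l\in\{0,1\}$, and $y$ runs over monomials in the $\mu$-classes of a point, of loops in $S$, and of $S$. This is Mu\~noz's theorem \cite{Mun1}; see \cite[Section 7.1]{KM10} for the passage to the gauge group used here.

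\item\label{I:torus} When $S$ is a torus, the integral version $R$ of this group is $\Z^2$. It is generated by two acyclic flat connections, which are the relative invariants $\xi_0(1)$ and $\xi_1(1)$. With suitable signs, $x/2$ interchanges them.
\end{enumerate}

The construction in \ref{I:mu} is usually written for orientable $F$, but orientability plays no part in it. One pulls back representatives of the classes from neighborhoods of surfaces in general position. A bubble off $F$ lowers the dimension by $8$ and lies on at most two of these surfaces. A bubble on $F$ lowers the dimension by at least $4$ and lies on at most one. So no bubbling occurs in the cut-down spaces of dimension at most one. The same count, applied to a homology between two surfaces, shows that only the class $[\Sigma]\in H_2(W;\Q)$ matters.

\subsection{The invariant}
Let $T$ be a torus of square zero in a closed four-manifold $X$ with $b^+>1$, and suppose that its exterior $\Xo$ is simply connected. Remove from $X$ the neighborhoods of two parallel copies of $T$ lying outside $\Xo$. The result is a cobordism $Z\supset\Xo$ from $T^3$ to $T^3$. We always equip its ends as in \ref{I:torus}.

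Fix a primitive vector $r\in R$ with $xr=-2r$. Let $F\subset\Xo$ be a closed surface, possibly empty or disconnected, and let $\omega$ be a bundle for $F$ in $Z$. Let $z$ be a monomial in classes from $H_2(\Xo;\Q)$. The map of $(Z,F,\omega)$ cut down by $z$ commutes with $x$, so it multiplies $r$ by a rational number
\[
\inv{F,\omega;z},
\]
defined up to sign. We call $z$ \emph{integral} if each of its factors lies in $8H_2(\Xo;\Z)$. This includes $z=1$.

\begin{definition}
Let $v$ be the $2$-adic valuation, with $v(0)=\infty$. Define
\[
m_z(F)=\min_\omega\, v\inv{F,\omega;z}\ \in\ \Z\cup\{\infty\},
\]
where $\omega$ runs over the finitely many bundles for $F$.
\end{definition}

\begin{lemma}\label{lem:integral}
If $F$ is connected and non-orientable and $z$ is integral, then $m_z(F)\ge0$.
\end{lemma}

\begin{proof}
An oriented surface representing a class in $2H_2(\Xo;\Z)$ meets $F$ an even number of times. We remove the intersections in pairs by tubing along arcs in $F$. Since $F$ is non-orientable, the arcs can be chosen so that the tubes respect the orientation. Each factor of $z$ is therefore $4[\Sigma]$ for some $\Sigma$ disjoint from $F$. By \ref{I:mu} the map preserves $R$, so its eigenvalue on $r$ is an integer.
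\end{proof}

The manifold $X$ contains a torus of square zero that is non-zero mod $2$, so it has simple type \cite[Proposition 9.3]{Mun2}. Its Donaldson series is $\DD^w_X(h)=D^w_X((1+x/2)e^h)$.

\begin{lemma}\label{lem:donaldson}
If $w\cdot T$ is odd and $\omega$ is dual to $w$, then $\inv{\emptyset,\omega;z}=\pm D_X^w((1+x/2)z)$.
\end{lemma}

\begin{proof}
The map on $R\otimes\Q$ commutes with $x$, so it equals $A+Bx/2$ for some $A,B\in\Q$. Fill in both ends of $Z$ and apply \ref{I:torus}. This shows that $A$ and $B$ are, up to order and signs, $D^w_X(z)$ and $D^w_X(xz)/2$. One of these vanishes for degree reasons, and the eigenvalue on $r$ is $A-B$.
\end{proof}

\section{The bound on the Euler number}\label{sec:bound}

To \emph{add a tube} to $F$ is to do surgery along an embedded $D^2\times[0,1]$ that meets $F$ in $D^2\times\{0,1\}$. This changes neither $e(F)$ nor the mod $2$ class of $F$. Write $F_{(j)}$ for the connected sum of $F$ with $j$ unknotted tori. The main technical result of this section is the following.

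\begin{prop}\label{prop:moves}
Let $F\subset \Xo$ be a closed connected surface, and let $z$ be any monomial.
\begin{enumerate}
\item $m_z(F_{(2)})=m_z(F)+4$.
\item If $F'$ is obtained by adding any tube to $F$, then $m_z(F')=m_z(F_{(1)})$.
\item $m_z(F\#\RP)\le m_z(F)$.
\item Blow up a point of $\Xo\setminus F$, with exceptional sphere $E$. In the blow-up, the values of $m_z$ on $F$ and on $F\#E$ are at most the original $m_z(F)$.
\end{enumerate}
\end{prop}

Before proving it, we draw the consequence that we need.

\subsection{Comparing homologous surfaces}
The following is a case of the theorem of Baykur and Sunukjian \cite{BS}. We include a short proof of this case.

\begin{theorem}\label{thm:stable}
Two closed non-orientable surfaces in $\Xo$ with the same mod $2$ class and the same Euler number become isotopic after adding tubes.
\end{theorem}

\begin{proof}
The residue of $e+2\chi$ mod $4$ depends only on the mod $2$ class \cite{Yam}. So, after adding tubes, the two surfaces are embeddings of the same abstract surface $N$. Since $\Xo$ is simply connected, maps $N\to\Xo$ are classified up to homotopy by $H^2(N;\pi_2\Xo)=H_2(\Xo;\Z/2)$. Hence the embeddings are homotopic. By \cite{Hir}, the only obstruction to a regular homotopy is half the difference of the Euler numbers, which is zero. We may arrange a generic regular homotopy so that its finger moves precede its Whitney moves \cite{FQ}. Thus there is an immersed surface $G$ obtained from each embedding by disjoint finger moves.

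A double point can be resolved by either of two annuli. One raises the Euler number by $2$ and the other lowers it by $2$. The two systems of finger moves give two perfect matchings of the double points of $G$. The union of two perfect matchings is a bipartite graph. So we can resolve $G$ in such a way that matched points receive opposite resolutions, for both matchings at once.

In a movie, a finger move is a crossing change followed by its reverse. Opposite resolutions are the oriented resolutions for some orientations of the two strands. They replace the crossing change by band moves $b_1,b_2$, and its reverse by $b_2^{-1},b_1^{-1}$. A band move followed by its reverse is a tube, so the resolved finger move consists of two tubes. The resolution of $G$ is therefore obtained from either surface by adding tubes.
\end{proof}

\begin{theorem}\label{thm:compare}
Let $F,S\subset\Xo$ be closed surfaces in the same mod $2$ class, and let $z$ be integral. Then
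\[
\ex(F)\le \ex(S)+2m_z(S)+4 .
\]
\end{theorem}

\begin{proof}
We may assume that $m_z(S)$ is finite. The two Euler numbers have the same parity. Add copies of $\RP$ to both surfaces until they are non-orientable and their Euler numbers agree. This does not change the excesses and does not increase $m_z(S)$.

By Theorem~\ref{thm:stable}, adding $i$ tubes to $F$ and $j$ tubes to $S$ produces isotopic surfaces. Adding one more tube to both if necessary, we assume that $j$ is even. Repeated use of parts (1) and (2) of Proposition~\ref{prop:moves} gives
\[
m_z(F_{(i)})=m_z(S_{(j)})=m_z(S)+2j .
\]
Lemma~\ref{lem:integral} applies to $F$ and to $F_{(1)}$, so part (1) also gives $m_z(F_{(i)})\ge 2i-2$. Finally $b_1(F)+2i=b_1(S)+2j$, and hence
\[
\ex(F)-\ex(S)=4(i-j)\le 2m_z(S)+4.\qedhere
\]
\end{proof}

\subsection{Local calculations}
Let $U_n$ be an $n$-component unlink in a ball in $T^3$. Let $V_n$ be the generalized $(-2)$-eigenspace of $x$ on the Floer homology of $(T^3,U_n)$. A surface in a four-ball with boundary $U_n$, together with a bundle, gives a cobordism from $T^3$ to $(T^3,U_n)$ by boundary sum with $[0,1]\times T^3$. The image of $r$ is a vector in $V_n$. The same applies to a surface in a blown-up ball.

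These vectors control our invariants. Suppose that a ball $B\subset\Xo$ misses $\omega$ and that $F\cap\partial B=U_n$. Represent the factors of $z$ outside $B$, and join $B$ to the incoming end of $Z$ by a generic arc. Cutting off a neighborhood of the end, the arc and $B$ factors $Z$ through $(T^3,U_n)$. Thus $\inv{F,\omega;z}$ is the value on the vector of $(B,F\cap B)$ of a linear functional that depends only on the data outside $B$. We call this property \emph{locality}.

Let $c$ be the map from the homology of $(T^3,U_1)$ to $R\otimes\Q$ induced by a disk.

\begin{lemma}\label{lem:eval}
Let $(N,P)$ be one of $(S^4,S^2)$, $(S^4,\RP)$ and $(\CPb,E)$. Remove a ball centered on $P$, and let $u$ be the map of the resulting cobordism from $T^3$ to $(T^3,U_1)$. For a suitable bundle on $(N,P)$, we have $cu=0$, and $c\sigma u$ is a signed permutation of the two generators of $R$. The map of $([0,1]\times T^3)\#\CPb$ with no surface is also a signed permutation.
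\end{lemma}

\begin{proof}
By the index formula of \cite[Section 2]{KM11}, the moduli space of energy $\kappa\geq 0$ on $(\R\times T^3)\#(N,P)$ has dimension
\[
8\kappa+\chi(P)+\tfrac12e(P).
\]
This is positive in all three cases, so $cu=0$. We show that for each incoming generator the two-dimensional moduli space is a regular copy of $SO(3)/SO(2)=S^2$, parametrizing the position of the meridional axis. The plane bundle in \ref{I:sigma} restricts to $TS^2$, so $\sigma$ evaluates to $\pm1$ on this sphere.

In the first two cases dimension two means $\kappa=0$. The orbifold fundamental group of $(S^4,P)$ is $\Z/2$, and we take the bundle of the flat connection with holonomy $\operatorname{diag}(1,-1,-1)$. The flat connections on the connected sum form the asserted sphere. The flat connections on $T^3$ are acyclic, so the twisted second cohomology of the connected sum is $\R^2\otimes H^2(\widetilde N)$, where $\widetilde N$ is the double branched cover. This cover is $S^4$ in the first case. In the second it is $\CPb$, since its signature is $-e(P)/2$. So there is no self-dual part, and the sphere is regular. The same reasoning handles the blow-up with no surface, where the zero-dimensional moduli space consists of one regular flat connection for each generator.

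In the third case we take the trivial bundle on $\CPb\setminus E$. Dimension two means $\kappa=1/16$. Bubbles and non-constant trajectories have energy at least $1/2$. So, as the neck of the connected sum shrinks, solutions converge to a flat connection on $\R\times T^3$ and an instanton of energy $1/16$ on the orbifold $(\CPb,E)$. The latter has index $-1$, so for a generic metric it is reducible \cite{KM93}. It has the form $\R\oplus\Lambda$, where $c_1(\Lambda)=dE$ with $d\in\frac12+\Z$ and $\kappa=d^2/4$. Hence there is exactly one such $SO(3)$ connection, and its stabilizer is $SO(2)$. If it is unobstructed, the gluing theorem \cite[Section 7.2]{DK} gives the asserted sphere.

Being unobstructed is an open condition, so it suffices to check it for one metric. Regard $\CPb$ as the conformal compactification of the blow-up of $\C^2$. Give the blow-up an orbifold K\"ahler metric that is Euclidean outside a compact set. Such a metric is obtained by adding to the potential $|z|^2$ small cut-off multiples, first of $\log|z|^2$ and then of $|z|$.

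We have $\Lambda=\mathcal O(E/2)$, and its canonical section $s$ trivializes it over $\C^2\setminus0$. Start with a Hermitian metric for which $|s|=1$ outside a compact set, and solve a Poisson equation. This exhibits the anti-self-dual connection as the Chern connection of a metric with $|s|\to1$ at infinity.

An element of the obstruction space is a closed self-dual $\Lambda$-valued form
\[
\phi=f\Omega+\phi^{2,0}+\phi^{0,2}
\]
that decays at infinity, where $\Omega$ is the K\"ahler form. Applying $\bar\partial$ to the $(2,1)$ part of $d\phi=0$ gives $\nabla^*\nabla f=0$, so $f=0$ by the maximum principle. Then $\phi^{2,0}$ and the conjugate of $\phi^{0,2}$ are holomorphic. In the trivialization $s$ they become holomorphic functions on $\C^2\setminus 0$ that tend to zero at infinity. They vanish by Hartogs' theorem.
\end{proof}

\begin{lemma}\label{lem:vanish}
Suppose that a ball $B$ meets a closed surface $F$ in an unknotted annulus, or in an unknotted orientable surface with one boundary circle. If the map of $(F,\omega)$ is non-zero, then $\omega$ has a representative disjoint from $B$.
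\end{lemma}

\begin{proof}
We must show that $w_2$ vanishes on $B\setminus F$. For the annulus, $H_2(B\setminus F)$ is generated by a sphere in $\partial B$ that separates the two boundary circles. If $w_2$ is non-zero on this sphere, the cobordism factors through a three-manifold with no flat connections, so its map is zero.

In the other case, $H_2(B\setminus F)$ is generated by the rim tori over the curves of a standard basis of $H_1(F\cap B)$. Each of these curves bounds a compressing disk, whose neighborhood is a ball meeting $F$ in an unknotted annulus. So the first case applies to each generator.
\end{proof}

Let $d_j\in V_1$ be the vector of the unknotted surface of genus $j$ with boundary $U_1$. Let $d_{ij}\in V_2$ be the vector of a split union of two such surfaces. Let $\alpha\in V_2$ be the vector of the unknotted annulus, and orient $U_2$ as its boundary. In all these cases $\omega$ is empty in the ball. Finally, let $\alpha'\in V_2$ be the vector of the same annulus when $\omega$ is a compressing disk for its core.

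\begin{lemma}\label{lem:relations}
On $V_1$ we have $\sigma^2=4$. The three surfaces of Lemma~\ref{lem:eval} all have vector $\pm d_0$. With suitable choices of signs,
\begin{gather*}
d_j=(2\sigma)^jd_0,\qquad d_{ij}=(2\sigma_1)^i(2\sigma_2)^jd_{00},\\
2\alpha=d_{10}+d_{01},\qquad 2\alpha'=d_{10}-d_{01}.
\end{gather*}
\end{lemma}

\begin{proof}
The flat connections on $(T^3,U_n)$ form two Morse--Bott copies of $(S^2)^n$. So the Floer homology has dimension at most $2^{n+1}$. Apply the map of $n$ disks to the two eigenvectors of $x$ in $R\otimes\Q$, and then apply the square-free monomials in $\sigma_1,\dots,\sigma_n$. This gives $2^{n+1}$ eigenvectors of $x$. We test them by applying another such monomial and capping with disks. By Lemma~\ref{lem:eval} and \eqref{eq:sigma}, a sphere carrying $0$, $1$ or $2$ copies of $\sigma$ evaluates to $0$, $\pm1$ or $0$ respectively. So the test pairing is non-degenerate, and the vectors form a basis.

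In particular $x=-2$ and $\sigma_i^2=4$ on $V_n$, and a vector in $V_n$ is determined by its test values. The three surfaces of Lemma~\ref{lem:eval} all have test values $0$ and $\pm1$, so their vectors are $\pm d_0$.

By \ref{I:sigma}, $\sigma_1\alpha=\sigma_2\alpha$. Capping one end of the annulus gives a disk. So the test values of $\alpha$ for $1,\sigma_1,\sigma_2,\sigma_1\sigma_2$ are $\pm(0,1,1,0)$, and therefore $\alpha=\pm(\sigma_1+\sigma_2)d_{00}$. Apply this to the neck of a handle in an oriented surface, and move both base points to the boundary. We find that a handle acts as $\pm2\sigma$. This proves the formulas for $d_j$, $d_{ij}$ and $\alpha$.

Next, cap the two circles of $U_2$ by unknotted surfaces of genera $k,l\in\{0,1\}$. For $i,j\in\{0,1\}$, this sends $d_{ij}$ to $\pm4r$ if $i+k=j+l=1$, and to zero otherwise. The core of the annulus separates the capped surface, so its compressing disk becomes homologically trivial relative to that surface. Hence $\alpha'$ and $\alpha$ have the same value, up to sign, under each of the four cappings. It follows that $2\alpha'=\pm d_{10}\pm d_{01}$.

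To find the relative sign, cap with a second annulus instead. This sends $d_{10}$ and $d_{01}$ to the same non-zero vector. It turns $\alpha'$ into an unknotted torus, and $\omega$ meets the rim torus over a curve dual to the core exactly once. By Lemma~\ref{lem:vanish}, $\alpha'$ is sent to zero. So the two signs are opposite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moves}]
Let $B$ be a ball in which $F_{(j)}$ differs from $F$. By Lemma~\ref{lem:vanish}, only the bundles for $F_{(j)}$ that miss $B$ contribute to $m_z$. These correspond bijectively to the bundles for $F$. This follows from the Mayer--Vietoris sequence, because the generator of $H^1(\partial B\setminus U_1;\Z/2)$ extends over the complement of either surface in $B$. Sliding $B$ along $F$ respects the correspondence. Since $F$ is connected, each bundle $\omega$ for $F$ thus gives a number $\inv{F_{(j)},\omega;z}$ that is independent, up to sign, of where the handles are placed.

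Part (1) now follows from locality and $d_2=16d_0$.

For part (2), let $B$ be a neighborhood of the solid tube. It meets $F'$ in an unknotted annulus and $F$ in two disks. Suppose that $\omega$ misses $B$, and let $\omega'$ be its union with the compressing disk of the tube. By locality and Lemma~\ref{lem:relations},
\[
\inv{F',\omega;z}=\pm\tfrac12(y_1+y_2),\qquad \inv{F',\omega';z}=\pm\tfrac12(y_1-y_2),
\]
where each $y_i$ equals $\pm\inv{F_{(1)},\omega;z}$. So one of the two invariants is zero and the other is $\pm\inv{F_{(1)},\omega;z}$. Every bundle for $F$ has a representative that misses $B$. By Lemma~\ref{lem:vanish}, so does every bundle for $F'$ with non-zero invariant. Taking minima gives (2).

Parts (3) and (4) follow from locality, the second sentence of Lemma~\ref{lem:relations}, and the last sentence of Lemma~\ref{lem:eval}.
\end{proof}

\section{Adjunction inequalities from $m$}\label{sec:adj}

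To apply Theorem~\ref{thm:compare} we need surfaces for which $m_z$ is finite. They are supplied by the next two propositions.

\begin{prop}\label{prop:model}
Let $(X,T)$ be as in Theorem~\ref{thm:main}, and let $a\in H_2(\Xo;\Z/2)$. For some $n$ there are a closed surface $S\subset\Xo\#n\CPb$ in the class $a+E_1+\dots+E_n$ and an integral monomial $z$ with $m_z(S)<\infty$.
\end{prop}

\begin{prop}\label{prop:ellmodel}
Let $X=E(M)$ with $M\ge2$, let $T$ be a regular fiber, and let $w\cdot T$ be odd. Suppose that $A\in H_2(\Xo;\Z)$ has $A^2=0$ and $w\cdot A$ odd. Then $A$ is represented by a surface $S$ with $\ex(S)+2m_1(S)\le-2$.
\end{prop}

We first deduce the results stated in the introduction.

\subsection{Proofs of the inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each of the finitely many classes $a$, fix $n_a$, $S_a$ and $z_a$ as in Proposition~\ref{prop:model}. The mod $2$ class of $F$ is the sum of some $a$ and of $\ell(F)$ exceptional classes.

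Work in $\Xo\#k\CPb\#n_a\CPb$. Sum $F$ with the $n_a$ new exceptional spheres, and sum $S_a$ with the $\ell(F)$ exceptional spheres that occur in $[F]$. The two resulting surfaces are homologous mod $2$. Each exceptional sphere has excess $-1$. So Theorem~\ref{thm:compare} and Proposition~\ref{prop:moves}(4) give
\[
\ex(F)-n_a\le \ex(S_a)-\ell(F)+2m_{z_a}(S_a)+4.
\]
Taking the maximum over $a$ gives a constant independent of $F$ and $k$.
\end{proof}

The nucleus $N(2)$ is obtained by attaching $2$-handles to $D^4$ along a $0$-framed right-handed trefoil and a $(-2)$-framed meridian. It is a Stein domain with hyperbolic intersection form. It contains a torus of square zero and a sphere meeting that torus once. It embeds in the complement of a regular fiber of $E(2)$. See \cite{GS} for these facts.

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Attach Stein $2$-handles to kill $\pi_1(W)$, and take the boundary sum with two copies of $N(2)$. Call the resulting Stein domain $W'$. By \cite{Eli}, $W'$ embeds symplectically in a closed symplectic manifold $X$, obtained by attaching a $2$-handle and then a Lefschetz fibration over the disk. The fundamental group of the last piece is carried by its boundary, so $X$ is simply connected. The two nuclei ensure that $b^+(X)>1$.

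Let $T$ be the torus in one of the nuclei. It is disjoint from $W$, and the dual sphere shows that its exterior is simply connected. The symplectic form is exact on $W'$. After a small perturbation and a rescaling, it is therefore integral, and its Poincar\'e dual $h$ is orthogonal to $[T]$.

Sivek \cite[Theorem 1.1]{Siv} proved that if a closed symplectic four-manifold has simple type, $b_1=0$ and $b^+>1$, and $h$ is dual to an integral symplectic form, then $\DD^w_X$ is not identically zero on the multiples of $h$, for any $w$. So Theorem~\ref{thm:main} applies to $(X,T)$, and $W\subset\Xo$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
Write $[F]$ as the sum of $\ell(F)$ exceptional classes and the reduction of a class $A_0\in H_2(E(n)^\circ;\Z)$. Let $N$ be a positive multiple of $8$, and put $M=Nn+2$. Then $E(M)^\circ$ contains, disjointly, $N$ copies of $E(n)^\circ$, one copy of $E(2)^\circ$, and a parallel copy of the fiber $T$.

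The form of $E(2)^\circ$ represents every even integer. So we can choose $B\in H_2(E(2)^\circ;\Z)$ with $4B^2=-NA_0^2$. Fix $w$ with $w\cdot T$ odd. Let $A$ be the sum of the $N$ copies of $A_0$ and of $2B+\epsilon[T]$, where $\epsilon\in\{0,1\}$ is chosen to make $w\cdot A$ odd. Then $A^2=0$. Let $S$ be the surface given by Proposition~\ref{prop:ellmodel}.

In $E(M)^\circ\#Nk\CPb$, form the connected sum of $N$ copies of $F$ and $\epsilon$ fibers. It is homologous mod $2$ to the sum of $S$ and $N\ell(F)$ exceptional spheres. Theorem~\ref{thm:compare} and Proposition~\ref{prop:moves}(4) give
\[
N\ex(F)-4\epsilon\le 2-N\ell(F).
\]
Letting $N\to\infty$, we get $\ex(F)+\ell(F)\le0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Cut the four-manifold along the $T^3$ lying over a non-separating circle in the base, chosen transverse to $F$. The result is $E(n)$ with two fiber neighborhoods removed. Stack $N$ copies of it and close both ends with $E(1)^\circ$, obtaining $E(Nn+2)$. The $N$ copies of the cut surface fit together. Cap their boundary by surfaces in the two copies of $E(1)^\circ$, chosen independently of $N$.

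The closed surface obtained has Euler number $Ne(F)+O(1)$, Euler characteristic $N\chi(F)+O(1)$, and at most $N+O(1)$ components. A connected surface has $\ex=e+2\chi-4$. So the connected sum of the components has excess at least $N\ex(F)-O(1)$. It meets a fixed fiber in the first cap in an even number of points, independent of $N$. We remove these points with a bounded number of tubes. Theorem~\ref{thm:elliptic} now gives $N\ex(F)\le O(1)$, so $\ex(F)\le 0$.
\end{proof}

\subsection{Surfaces with non-zero invariant}
Both propositions follow from the observation that two parallel copies of a surface become unknotted when they are tubed together.

\begin{lemma}\label{lem:double}
Let $S\subset\Xo$ be an oriented surface of genus $g$ and square zero, and let $S'$ be a parallel copy. Let $\omega$ be a bundle for the empty surface, transverse to $S$ and $S'$. Then
\begin{equation}\label{eq:double}
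2^{4g+2}\inv{\emptyset,\omega;z}=\pm\inv{S_{(2)}\sqcup S',\omega;z}\pm\inv{S_{(1)}\sqcup S'_{(1)},\omega;z}.
\end{equation}
\end{lemma}

\begin{proof}
Join $S$ to $S'$ by a short tube that misses $\omega$. The resulting surface $G$ bounds the handlebody $(S\setminus\text{disk})\times[0,1]$. Since $\Xo$ is simply connected, the handlebody can be moved into a ball, and so $G$ is unknotted \cite{HK}. Thus $G_{(1)}$ is an unknotted surface of genus $2g+1$. As $\omega$ has no boundary on it, $\omega$ can be moved off the ball within its class.

By Lemma~\ref{lem:relations}, $cd_{2g+1}=\pm2^{4g+1}r$. Hence $\inv{G_{(1)},\omega;z}=\pm2^{4g+1}\inv{\emptyset,\omega;z}$. Now apply the relation $2\alpha=d_{10}+d_{01}$ to the short tube.
\end{proof}

In the two proofs below, $S$ has positive genus, and the trivial handles are placed inside disjoint tubular neighborhoods of $S$ and $S'$.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
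Since $b^+(X)>1$, the group $H_2(\Xo;\Z)$ contains a class of positive square. So $a$ has an integral lift $A$ with $n=A^2\ge2$. In the $n$-fold blow-up $\widetilde X$, represent $A-E_1-\dots-E_n$ by an oriented surface $S$ disjoint from $T$. It has square zero. Choose $\tilde w\in\{w,w+E_1\}$ with $\tilde w\cdot S$ odd. The blow-up formula \cite{FS96} gives
\[
\DD^{\tilde w}_{\widetilde X}\Bigl(h+\sum t_iE_i\Bigr)=\pm\DD^w_X(h)\,e^{-\sum t_i^2/2}\,f(t_1)\prod_{i>1}\cosh t_i,
\]
where $f$ is $\cosh$ or $\sinh$. Take $h$ orthogonal to $[T]$ with $\DD^w_X(h)\ne0$. Put $t_1=1$, and choose the other $t_i$ so that the argument is orthogonal to $[S]$. The value is non-zero. By Lemma~\ref{lem:donaldson}, there is a monomial $z_0$ in classes orthogonal to $[S]$ such that $\inv{\emptyset,\omega;z_0}\ne0$, where $\omega$ is dual to $\tilde w$. We represent the factors of $z_0$ away from the neighborhoods of $S$ and $S'$.

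By Lemma~\ref{lem:double}, $\inv{S_{(i)}\sqcup S'_{(j)},\omega;z_0}\neq0$ for some $i$ and $j$. Since $\omega\cdot S'$ is odd, we may cut along the boundary of the neighborhood of $S'$. By \ref{I:munoz}, the relative invariant of this neighborhood, with the surface $S'_{(j)}$ in it, is a linear combination of the vectors $\xi_l(y)$. Hence the invariant of $S_{(i)}$ alone, with bundle $\omega+l[S']$ and cut down by $z_0y$, is non-zero for some $l$ and $y$.

The sphere $E_1$ meets $S$ algebraically once, so loops in $S'$ are null-homologous in the complement of $S_{(i)}$. Thus $y$ contains no loop classes. The point class acts by $-2$. So we may take $y$ to be a power of $[S]$. A multiple $z$ of $z_0y$ is integral, and $m_z(S_{(i)})<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ellmodel}]
For every $w'$ with $w'\cdot T$ odd we have \cite{KM95,FS97}
\[
\DD^{w'}_{E(M)}(h)=\pm e^{h\cdot h/2}\cosh^{M-2}(T\cdot h).
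\]
By Lemma~\ref{lem:donaldson}, the invariant of the empty surface is therefore $\pm1$ for $z=1$, and zero when $z$ is a positive power of $A$.

Represent $A$ by an oriented surface $S$ of genus $g\ge1$, and let $\omega$ be dual to $w$. Remove the neighborhoods of $S$ and $S'$ from $Z$. What remains defines a bilinear form $\beta$ on the group in \ref{I:munoz}: we insert two vectors at the two new ends and take the eigenvalue on $r$. Write $\xi_l=\xi_l(1)$. By the previous paragraph, all four numbers $\beta(\xi_l,\xi_{l'})$ are $\pm1$. Moreover $\beta(\xi_l(y),\xi_{l'}(y'))$ vanishes if $yy'$ contains $[S]$ or a loop class, and the point class acts by $-2$. So each $\xi_l(y)$ is a multiple of $\xi_l$ modulo the left kernel of $\beta$, and likewise modulo the right kernel.

A $2\times2$ matrix with entries $\pm1$ either has rank one, or has an inverse with entries $\pm\frac12$. In both cases it follows that, for all vectors $\eta$ and $\eta'$, the number $2\beta(\eta,\eta')$ is an integer combination of the products $\beta(\eta,\xi_l)\beta(\xi_{l'},\eta')$. Apply this to the relative invariants of the neighborhoods containing $S_{(i)}$ and $S'_{(j)}$. We get
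\[
v\inv{S_{(i)}\sqcup S'_{(j)},\omega;1}\ge m_1(S_{(i)})+m_1(S_{(j)})-1 .
\]
Together with \eqref{eq:double} and Proposition~\ref{prop:moves}(1), this gives
\[
\min\{2m_1(S)+4,\ 2m_1(S_{(1)})\}\le 4g+3.
\]
So $m_1(S)\le 2g-1$ or $m_1(S_{(1)})\le 2g+1$. Since $\ex(S)=-4g$ and $\ex(S_{(1)})=-4g-4$, one of these two surfaces has the required property.
\end{proof}

\section{Computations}\label{sec:comp}

We now prove Theorem~\ref{thm:cables}.

\subsection{Pinch moves}
Let $a,b\ge0$ be coprime. The Euclidean algorithm tiles an $a\times b$ rectangle by squares. Let $o(a,b)$ be the number of these squares that have odd side. Thus
\begin{equation}\label{eq:o}
o(1,0)=0,\qquad o(a,b)=o(b,a),\qquad o(a+b,b)=o(a,b)+[b],
\end{equation}
where $[b]\in\{0,1\}$ is the parity of $b$.

A pair $(p,q)\ne(1,1)$ of coprime positive integers is uniquely the sum of two non-negative vectors $u\ge u'$ that form a basis of $\Z^2$. The pinch move replaces $u+u'$ by $u-u'$; see \cite{Bat,JVC}. It preserves the parities of $p$ and $q$.

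\begin{lemma}\label{lem:pinch}
A pinch move lowers $o$ by two. In particular $o(p,q)\ge2\vartheta(p,q)$, with equality if $p$ is even.
\end{lemma}

\begin{proof}
The first claim holds for $(2,1)\mapsto(0,1)$. The pinch move commutes with interchanging the coordinates, and with $(a,b)\mapsto(a+b,b)$. The claim therefore follows by induction from \eqref{eq:o}. If $p$ is even, the sequence of pinch moves ends at $(0,1)$.
\end{proof}

\subsection{The two bounds on the Euler number}
Let $V_n$ be the usual non-increasing sequence of concordance invariants from knot Floer homology.

\begin{lemma}\label{lem:lower}
If $p,q>0$ and $F\subset D^4$ is bounded by $K_{p,q}$, then
\[
e(F)+pq\ge o(p,q)-8V_0(K)-2b_1(F).
\]
\end{lemma}

\begin{proof}
For torus knots we have $\upsilon(T_{a+b,b})=\upsilon(T_{a,b})+\upsilon(T_{b,b+1})$ by \cite{FK}, and $\upsilon(T_{b,b+1})=-\lfloor b^2/4\rfloor$ by \cite{Ups}. Summing over the squares of the tiling gives
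\[
4\upsilon(T_{p,q})=o(p,q)-pq.
\]

For any knot $J$, the number $-\upsilon(J)$ is the least $s$ such that the subcomplex $\{i+j\le s\}$ of $CFK^\infty(J)$ carries the generator of the homology in degree zero \cite{Liv}. Similarly, $V_n(J)$ is the least $s$ such that $\{i\le s,\ j\le s+n\}$ carries it. So $-\upsilon(J)\le 2V_n(J)+n$. The complex of $T_{p,q}$ is a symmetric staircase, so for this knot equality holds for some $n$ between $0$ and the genus.

Wu's cabling formula \cite{Wu} implies that $V_n(K_{p,q})\le V_n(T_{p,q})+V_0(K)$ for $0\le n\le pq/2$. Hence $\upsilon(K_{p,q})\ge\upsilon(T_{p,q})-2V_0(K)$. Now apply \eqref{eq:OSS}.
\end{proof}

Put $t=\tb(K)$. For $i\ge0$, let $W_i$ be obtained from $D^4$ by attaching $2$-handles $h_0,\dots,h_i$ as follows. The handle $h_0$ is attached along $K$ with framing $t-1$. Each later handle is attached along a meridian of the previous attaching circle, with framing $-2$. Every framing is one less than the Thurston--Bennequin number of a Legendrian representative, so $W_i$ is a Stein domain \cite[Chapter 11]{GS}. Let $C_i$ be a constant for $W_i$ as in Theorem~\ref{thm:stein}.

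\begin{lemma}\label{lem:upper}
Suppose that $0<q/p<t$. Put $s=tp-q$, write $p=is+a$ with $0\le a<s$, and put $b=s-a$. If $F\subset D^4$ is bounded by $K_{p,q}$, then
\[
e(F)+pq\le 2b_1(F)+C_i-o(a,b).
\]
\end{lemma}

\begin{proof}
Use longitude and meridian coordinates on the boundary torus of the exterior of $K$. For $j\ge-1$ put
\[
u_j=(j+1)(1,t)-(0,1).
\]
Then $-u_{-1}$ is the meridian, $u_0$ is the framing of $h_0$, and $u_{j}=2u_{j-1}-u_{j-2}$. Set $W_{-1}=D^4$. By induction, $\partial W_{j-1}$ is the union of the exterior of $K$ and a solid torus with meridian $-u_{j-1}$, and $h_j$ is attached along this solid torus with framing $u_j$. All the bases $(-u_{j-1},u_j)$ have the same orientation.

We have $(p,q)=au_i+bu_{i-1}$. Extend $F$ through collars to a surface properly embedded in $W_{i-1}$. Its boundary is the $(a,-b)$ curve in the attaching region of $h_i$. The attaching map reverses orientation, so in $\partial h_i=S^3$ this curve is the positive torus knot $T_{a,b}$.

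Blow up $h_i$ as in the embedded resolution of the plane curve $z_1^a=z_2^b$. The multiplicities are the sides of the squares that tile the $a\times b$ rectangle. The proper transform is a disk bounded by $T_{a,b}$. It has Euler number $-ab$, and it meets exactly $o(a,b)$ exceptional classes oddly. If $a=0$, it is simply a meridian disk.

The union of $F$ and this disk is a closed surface $\widehat F$ in a blow-up of $W_i$. Relative to the framing of their common boundary given by the torus, $F$ has Euler number $e(F)+pq$, and the disk has Euler number $-ab+ab=0$. So
\[
e(\widehat F)=e(F)+pq,\qquad b_1(\widehat F)=b_1(F),\qquad \ell(\widehat F)=o(a,b).
\]
The lemma now follows from \eqref{eq:adj}.
\end{proof}

\subsection{Cables}

\begin{proof}[Proof of Theorem~\ref{thm:cables}]
The pinch moves give the upper bounds, since the trefoil bounds a M\"obius band. For the lower bounds we may assume that $p\ge2$. Lemmas~\ref{lem:lower} and~\ref{lem:upper} together give
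\begin{equation}\label{eq:final}
4\gamma_4(K_{p,q})\ge o(p,q)+o(a,b)-C_i-8V_0(K).
\end{equation}

Since $p=is+a$ and $s=a+b$, the recursion \eqref{eq:o} gives $o(a,b)\ge o(p,s)-i-1$. Let $q_0$ be the residue of $q$ mod $p$. Then $s$ has residue $p-q_0$, so $o(p,s)\ge o(q_0,p-q_0)$. Since $q<tp$, we also have $o(p,q)\le o(q_0,p-q_0)+t$. Hence
\[
o(a,b)\ge o(p,q)-t-i-1 .
\]
Finally $i\le p/s\le 1/(t-\rho)$, so only finitely many values of $i$ occur. The first statement now follows from \eqref{eq:final} and Lemma~\ref{lem:pinch}.

For the right-handed trefoil we have $t=1$ and $V_0=1$. If $q/p<1/2$, then $i=1$ and $(a,b)=(q,p-2q)$, so $o(a,b)\ge o(p,q)-2$. The manifold $W_1$ is the nucleus $N(2)$, so Theorem~\ref{thm:elliptic} allows us to take $C_1=0$. Thus \eqref{eq:final} gives $4\gamma_4(K_{p,q})\ge4\vartheta(p,q)-10$. Since $\gamma_4$ is an integer, $\gamma_4(K_{p,q})\ge\vartheta(p,q)-2$.
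\end{proof}

\begin{example}\label{ex:double}
Let $K$ be the untwisted positive Whitehead double of the right-handed trefoil, so that $\tb(K)=1$. The cables $K_{2n,1}$ have trivial Alexander polynomial, so they are topologically slice and have signature zero. Since $\vartheta(2n,1)=n$, Theorem~\ref{thm:cables} gives
\[
\gamma_4(K_{2n,1})=n+O(1).
\]
The pinch surface has $e=-2n$ and $b_1=n$, so \eqref{eq:OSS} gives $\upsilon(K_{2n,1})\le0$. The proof of Lemma~\ref{lem:lower} gives $\upsilon(K_{2n,1})\ge-2$. Thus the lower bound of \cite[Theorem 1.2]{OSS}, which compares $\upsilon$ with half the signature, is at most $2$ on the whole family.
\end{example}

\end{document}
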